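# Complete interpolating sequences in Fock spaces with arbitrary radial weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every radial weight and every $0<p\le\infty$, we decide whether the associated Fock space has a complete interpolating sequence, and we describe all such sequences. No smoothness, convexity or growth restriction is imposed, apart from finiteness of the moments.

## 1. Introduction

For $0<p<\infty$, let $\mu$ be a rotation invariant positive measure on $\mathbb C$ with unbounded support and finite moments, and put $\|f\|=\|f\|_{L^p(\mu)}$. For $p=\infty$, let $v\ge0$ be a radial function with unbounded support such that each $|z|^nv$ is bounded, and put $\|f\|=\sup|f|v$. The usual choices are $d\mu=e^{-p\varphi}dA$ and $v=e^{-\varphi}$.

Let $F$ be the space of entire functions with $\|f\|<\infty$, and let $K(z)$ be the norm of evaluation at $z$. An infinite set $\Lambda$ without finite accumulation points is a *complete interpolating sequence* (CIS) if $f\mapsto(f(\lambda)/K(\lambda))_{\lambda\in\Lambda}$ is an isomorphism of $F$ onto $\ell^p(\Lambda)$. For $p=\infty$ some authors normalize by $1/v$ instead of $K$. This amounts to requiring in addition that $K\asymp1/v$ on $\Lambda$.

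### Previous results

*Description.* For $\varphi=\alpha(\log^+|z|)^2$, the CIS were described by Baranov, Dumont, Hartmann and Kellay [2] for $p=2,\infty$, by Omari [14] for $1\le p<\infty$, and by Mironov [13] for all $p$. Kellay and Omari treated $(\log^+|z|)^\beta$, $1<\beta<2$, for $p=2,\infty$ in [10].

The most general description I know is their 2026 paper [11]. It covers all $p$, provided that $\psi(t)=\varphi(e^t)$ satisfies
$$\psi'\to\infty,\qquad \psi''>0\text{ is nonincreasing},\qquad |\psi'''|=O\big((\psi'')^{5/3}\big).$$
For $p=2$, related criteria for lacunary sequences are due to Belov, Mengestie and Seip [3].

*Existence for $p=2$.* The classical Fock space has no CIS (Seip [15]). For regular weights the threshold is $\log^2|z|$ (Borichev–Lyubarskii [4], Baranov–Belov–Borichev [1]), and Isaev and Yulmukhametov gave a criterion [9]. For irregular weights growth does not decide the question [7]. There are necessary conditions and, separately, sufficient conditions in terms of $\|z^n\|$ [8]. An irregular weight with a CIS having $n$ points on its $n$-th circle was constructed in [1].

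### New results

For real $\xi\ge0$ let $w_\xi=\||z|^\xi\|$. This is a log-convex function of $\xi$. Put
$$e_n(z)=\frac{z^n}{w_n},\qquad r_n=\frac{w_{n+1}}{w_n},\qquad M(z)=\max_{n\ge0}|e_n(z)|.$$
The sequence $r_n$ is nondecreasing and tends to $\infty$. We set $r_n=0$ for $n<0$. Then $M=|e_n|$ for $r_{n-1}\le|z|\le r_n$. Call $F$ **thin** if $r_{n+L}\ge2r_n$ for some $L$ and all $n$.

**Theorem A.**

(i) *If $0<p\le1$ or $p=\infty$, then $F$ has a CIS if and only if it is thin.*

(ii) *If $1<p<\infty$, then $F$ has a CIS if and only if*
$$\sup_{R>0}\int_{R\le|z|\le2R}M^p\,d\mu<\infty.\tag{1.1}$$

For $p=2$, this determines all radial Fock spaces with a Riesz basis of normalized reproducing kernels.

**Theorem B.** *Suppose that $0<p\le1$, or $p=\infty$, or $F$ is thin. Let $\Lambda=\{\lambda_n\}_{n\ge0}$ be ordered by modulus. Then $\Lambda$ is a CIS if and only if there are $c,C>0$ and $\theta\in(0,1)$ such that*

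- **(B1)** *$|\lambda-\lambda'|\ge c|\lambda|$ for distinct $\lambda,\lambda'\in\Lambda$;*
- **(B2)** *for $1\le m\le n$,*
$$\prod_{k=m}^n\frac{|\lambda_k|}{r_k}\le C\theta^{n-m},\qquad \prod_{k=m}^n\frac{r_{k-1}}{|\lambda_k|}\le C\theta^{n-m}.$$

For $\varphi=\alpha(\log^+|z|)^2$ we have $w_n\asymp\exp\frac{(n+2/p)^2}{4\alpha}$. Write $|\lambda_k|=\exp\frac{k+2/p+\delta_k}{2\alpha}$. Then (B2) says that $|\sum_{k=m}^n\delta_k|\le C+(\frac12-\varepsilon)(n-m)$ for some $\varepsilon>0$. This is the theorem of [2, 14, 13].

In the remaining spaces the arguments of the points matter as well. Given integers $0=n_0<n_1<\cdots$, put
$$E_k=e_{n_k},\qquad N_k=n_{k+1}-n_k,\qquad R_k=(w_{n_{k+1}}/w_{n_k})^{1/N_k},$$
so that $E_{k+1}=(z/R_k)^{N_k}E_k$. Call $(n_k)$ a **skeleton** if
$$M\lesssim\max_k|E_k|,\qquad \log\frac{R_{k+1}}{R_k}\gtrsim\frac1{N_k}+\frac1{N_{k+1}}.\tag{1.2}$$
Lemma 5 constructs a skeleton for every weight. Put $T_k=\{|z|=R_k\}$ and $\rho_k=R_k/N_k$, and define
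$$\rho(z)=\min_k\big(\rho_k+\big||z|-R_k\big|\big),\qquad \nu(r,s)=\#\{k:r<R_k\le s\}.$$

Moving one point does not affect the CIS property (Section 2), so we may assume $0\notin\Lambda$. Define
$$J(r)=\prod_{\lambda\in\Lambda}\max\Big(1,\frac r{|\lambda|}\Big),\qquad Q=\frac JM,\qquad d(z)=\min\Big(1,\frac{\operatorname{dist}(z,\Lambda)}{\rho(z)}\Big).$$

**Theorem C.** *Let $1<p<\infty$ and $1/p+1/p'=1$, and fix any skeleton. Then $\Lambda\not\ni0$ is a CIS if and only if the following hold for some $c,C>0$ and $\theta\in(0,1)$.*

- **(C1)** *$|\lambda-\lambda'|\ge c\rho(\lambda)$ for distinct $\lambda,\lambda'\in\Lambda$, and $\sum_{\lambda\in D(x,\delta)}\rho(\lambda)\le C(\delta+\rho(x))$ for every disc $D(x,\delta)$.*
- **(C2)** *For $0<r<s$,*
$$C^{-1}\theta^{-\nu(r,s)}\le\frac{Q(s)}{Q(r)}\le C\theta^{\nu(r,s)}\,\frac sr.$$
- **(C3)** *There is an entire function $G$ with simple zeros exactly on $\Lambda$ such that $W=|G|/(Md)$ satisfies*
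$$\|W\|_{L^p(D\cap T_j)}\,\|1/W\|_{L^{p'}(D\cap T_k)}\le C\operatorname{diam}D$$
*for all discs $D$ and all $j,k$ with $\frac12\le R_j/R_k\le2$. The norms are taken with respect to arc length.*

To my knowledge, no criterion for existence was known for general radial weights, even for $p=2$, and the CIS had not been described in any space that is not thin.

**Example.** Every $\mu$ carried by the circles $|z|=2^k$ satisfies (1.1), because each circle contributes at most $1$. Give the $k$-th circle mass $e^{-4^k}$. Then $\log w_n=O(n\log n)$, so $F$ is not thin. This discretized Gaussian therefore admits a CIS exactly when $1<p<\infty$.

The weight in (C3) is modelled on the Paley–Wiener theorem of Lyubarskii and Seip [12]. Section 4 adapts the ideas of Erdős–Kővári on sparse maximal terms and of Lusky on block decompositions. The averaging in Proposition 3 is in the spirit of [4]. The main new step is the combination of Lemmas 1 and 2, which needs no estimate of $K$.

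### Conventions and tools

Implied constants may depend on $F$, $\Lambda$ and the skeleton. The constants $c>0$ and $\theta\in(0,1)$ may change between occurrences. We write $m_q(f,r)$ for the normalized $L^q$ mean of $|f|$ on $|z|=r$. We use the following classical facts [5, 6], in which the constants depend only on $p$ and on the constants in the hypotheses.

- *Hardy.* For entire $f\ne0$ and $0<p\le\infty$, $\log m_p(f,r)$ is nondecreasing and convex in $\log r$.
- *Kolmogorov.* If $h$ is analytic in the unit disc, $\operatorname{Re}h>0$ and $h(0)>0$, then $|\{|h|>t\}|\lesssim h(0)/t$ on the circle.
- *M. Riesz, Muckenhoupt, Hunt–Muckenhoupt–Wheeden.* For $1<p<\infty$, the Riesz projection and the maximal operator are bounded on $L^p$ of the circle with an $A_p$ weight.
- *Carleson, Shapiro–Shields.* $H^p$ embeds in $L^p(\sigma)$ for a Carleson measure $\sigma$. Suppose that $Z$ is pseudohyperbolically separated and that the masses $1-|z|$, $z\in Z$, form a Carleson measure. Then the Blaschke product of $Z\setminus\{z\}$ is bounded below in modulus at $z$. Moreover, for $1<p<\infty$, data $c_z$ can be interpolated by some $h$ with $\|h\|_{H^p}^p\lesssim\sum|c_z|^p(1-|z|)$.

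A positive sequence *decays geometrically* if $s_n\le C\theta^{n-m}s_m$ for $m\le n$. Comparing successive tails or partial sums gives:

**(E)** If, for some $0<q<\infty$, either $\sum_{n\ge m}s_n^q\lesssim s_m^q$ for all $m$, or $\sum_{n\le m}s_n^{-q}\lesssim s_m^{-q}$ for all $m$, then $s_n$ decays geometrically.

Finally, put $e_\xi(r)=r^\xi/w_\xi$ for real $\xi$. Log-convexity gives, for $j\le\xi\le j+1$ (with $j\ge1$ in the second inequality),
$$e_\xi(r)\le e_{j+1}(r)\max(1,r_{j+1}/r),\qquad e_\xi(r)\le e_j(r)\max(1,r/r_{j-1}).\tag{1.3}$$

## 2. Necessary conditions for existence

In this section $0<p\le\infty$ and $\Lambda$ is a CIS. We take $p'=\infty$ for $p\le1$.

Let $\ell_\lambda\in F$ equal $1$ at $\lambda$ and $0$ on the rest of $\Lambda$. If it had a further zero $\zeta$, counting multiplicities, then $\ell_\lambda(z)(z-\lambda)/(z-\zeta)\in F$ would vanish on $\Lambda$, which is impossible. So, for a fixed $\lambda_0\in\Lambda$, the function $G=(z-\lambda_0)\ell_{\lambda_0}$ has simple zeros exactly on $\Lambda$. By uniqueness,
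$$\ell_\lambda(z)=\frac{G(z)}{G'(\lambda)(z-\lambda)}.$$

Moving $\lambda$ to a point $\zeta\notin\Lambda$ changes the restriction map by an operator of rank at most one. The new map is injective because $\ell_\lambda(\zeta)\ne0$, so it is again an isomorphism. We therefore assume $0\notin\Lambda$ and $G(0)=1$. By Jensen's formula, $J(r)$ is the geometric mean of $|G|$ on $|z|=r$.

For $x\in\mathbb C$ and $\delta>0$ put
$$\tau_\lambda=\frac{K(\lambda)}{|G'(\lambda)|},\qquad \Gamma(x,\delta)=\Big\|\Big(\frac{\tau_\lambda}{\delta+|\lambda-x|}\Big)_\lambda\Big\|_{\ell^{p'}}.$$

**Lemma 1.** *We have $\Gamma(x,\delta)<\infty$. There are $g_1,g_2\in F$, with $\|g_i\|\lesssim1$ uniformly in $x$ and $\delta$, such that*
$$\Gamma(x,\delta)\,G(z)=\frac{z-x}\delta\,g_1(z)+g_2(z).\tag{2.1}$$
*Moreover, for $f\in F$ and $z\notin\Lambda$,*
$$\frac{f(z)}{G(z)}=\sum_\lambda\frac{f(\lambda)}{G'(\lambda)(z-\lambda)}.\tag{2.2}$$

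*Proof.* Let $a$ be finitely supported with $\|a\|_{\ell^p}\le1$, and put $b_\lambda=a_\lambda K(\lambda)/(\delta+|\lambda-x|)$. The functions $g_1=\delta\sum b_\lambda\ell_\lambda$ and $g_2=\sum(x-\lambda)b_\lambda\ell_\lambda$ have norms $\lesssim1$, and
$$\frac{z-x}\delta g_1+g_2=G\sum_\lambda\frac{b_\lambda}{G'(\lambda)}.$$
The supremum over $a$ of the modulus of the last sum is $\Gamma(x,\delta)$. Evaluation at $0$ shows that it is finite. Choosing $a$ nearly extremal and rescaling gives (2.1).

By Hölder's inequality, $\sum f(\lambda)\ell_\lambda$ converges locally uniformly. Its partial sums are bounded in $F$, so its sum belongs to $F$. The sum agrees with $f$ on $\Lambda$, which proves (2.2). ∎

**Lemma 2.** *Let $|x|=R$ and $0<\delta\le2R$. Let $I=\{z:|z|=R,\ |z-x|\le\delta\}$, and let $J_I$ be the geometric mean of $|G|$ on $I$. For $f\in F$,*
$$\frac{\inf_I|f|}{J_I}\lesssim\sum_\lambda\frac{|f(\lambda)|}{|G'(\lambda)|(\delta+|\lambda-x|)}\lesssim\Gamma(x,\delta)\|f\|.\tag{2.3}$$

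*Proof.* The second inequality is Hölder's. For the first, rescale to $R=1$. On $I$, the terms of (2.2) with $|\lambda-x|\ge2\delta$ are bounded pointwise by a constant times the corresponding terms of (2.3). Write the remaining terms as $S=\sum c_\lambda/(z-\lambda)$.

For $|\lambda|\le1$, the function $1/(1-\lambda/z)$ has positive real part outside the unit circle. For $|\lambda|>1$, the function $1/(1-z/\lambda)$ has positive real part inside it. Express the two corresponding parts of $S$ through these functions and split the coefficients into four nonnegative parts. Kolmogorov's theorem gives $|\{|S|>t\}|\lesssim t^{-1}\sum|c_\lambda|$ on the circle.

Hence the normalized $L^{1/2}$ mean of $S$ on $I$ is $\lesssim\delta^{-1}\sum|c_\lambda|$. The geometric mean of $|f/G|$ does not exceed its $L^{1/2}$ mean, and (2.3) follows. ∎

Take $\delta=2R$ and $f=e_n$ with $e_n(R)=M(R)$. This gives
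$$1/Q(R)\lesssim\Gamma(0,R).\tag{2.4}$$
Since $J(r)\le m_p(G,r)$, identity (2.1) with $(x,\delta)=(0,R)$ gives
$$\Gamma(0,R)\frac R{R+r}J(r)\lesssim m_p(g_1,r)+m_p(g_2,r)\qquad(r>0).\tag{2.5}$$

**Necessity of (1.1).** For $R\le r\le2R$, (2.4) and (2.5) give
$$M(r)\lesssim\Gamma(0,r)J(r)\le\Gamma(0,R)J(r)\lesssim m_p(g_1,r)+m_p(g_2,r).$$
Raise this to the power $p$ and integrate against $\mu$. ∎

We also record the following consequence of (2.4) and (2.5), in which $g_1,g_2$ depend on $R$ but not on $r$:
$$\frac R{R+r}\,\frac{Q(r)}{Q(R)}\lesssim\frac{m_p(g_1,r)+m_p(g_2,r)}{M(r)}.\tag{2.6}$$

**Proposition 3.** *If $p\le1$ or $p=\infty$, and $F$ has a CIS, then $F$ is thin.*

*Proof.* Suppose not, and let $N$ be large. Thinness fails for $L=N^2$, so by pigeonholing $r_{n+N}\le2^{1/N}r_n$ for some $n$. Put $R=r_n$ and $\delta=R/N$.

For $g\in F$, Hardy's theorem gives $\xi\ge0$ with $m_p(g,r)\ge m_p(g,R)(r/R)^\xi$ for all $r$. Thus $m_p(g,R)\le e_\xi(R)\|g\|$. Apply the first inequality in (1.3) if $j\le n$, and the second if $j>n$. We obtain
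$$m_p(g,R)\le2M(R)\|g\|.\tag{2.7}$$

Let $P_m(\zeta)=\frac1m\sum_{j=0}^{m-1}\zeta^j$. Then
$$|P_m(\zeta)|\lesssim\frac{\max(1,|\zeta|^m)}{1+m|\zeta-1|},\qquad |P_m(\zeta)|\ge\tfrac12\ \text{ if }|\zeta|\le1,\ |\zeta-1|\le\tfrac1m.\tag{2.8}$$
Fix an integer $s>1/p$ and put $m=\lfloor N/s\rfloor$. For $|x|=R$ let $f_x(z)=e_n(z)P_m(z/x)^s$, and let $I=I_x$ be the arc of Lemma 2. Then $|f_x|\gtrsim M(R)$ on $I_x$, and
$$|f_x(z)|\lesssim\max(|e_n(z)|,|e_{n+N}(z)|)\,(1+|z-x|/\delta)^{-s}.$$
Integrating over circles gives $\|f_x\|\lesssim N^{-1/p}$.

*Case $p\le1$.* By (2.3), $M(R)\lesssim\Gamma(x,\delta)N^{-1/p}J_{I_x}$. Combining this with (2.1) and (2.7), we get
$$\frac1{2\pi R}\int_{|z|=R}\frac{|G(z)|^p\,|dz|}{(1+|z-x|/\delta)^p}\lesssim\frac1N\cdot\frac1{|I_x|}\int_{I_x}|G|^p|dz|.$$
Averaging over $x$ gives $(\log N)/N\lesssim1/N$, a contradiction.

*Case $p=\infty$.* By (2.1) and (2.7), $\Gamma(x,\delta)\lesssim M(R)/J_{I_x}$. Since $M\le K$, (2.3) gives
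$$\sum_\lambda\frac{\tau_\lambda}{\delta+|\lambda-x|}\le C_0\sum_\lambda\frac{\delta\,\tau_\lambda}{(\delta+|\lambda-x|)^2}.$$
The terms with $|\lambda-x|>2C_0\delta$ can be absorbed into the left side. Hence
$$\sum_\lambda\frac{\tau_\lambda}{\delta+|\lambda-x|}\le\frac{2C_0}\delta\sum_{|\lambda-x|\le2C_0\delta}\tau_\lambda.$$
Let $S$ be the sum of $\tau_\lambda$ over the points within $2C_0\delta$ of the circle $|z|=R$. The inequality shows that $S>0$. Averaging it over $x$ gives $S(\log N)/R\lesssim S/R$, again a contradiction. ∎

## 3. Thin spaces

If $F$ is thin, multiplying the ratios $e_{i+1}/e_i=z/r_i$ gives
$$|e_m(z)|\lesssim e^{-c(m-j)^2}|e_j(z)|\qquad(r_{j-1}\le|z|\le r_j).\tag{3.1}$$

**Lemma 4.** *Let $F$ be thin and $0<p\le\infty$. For entire $f=\sum y_ne_n$,*
$$\|f\|\asymp\|y\|_{\ell^p}\asymp\Big\|\Big(\sup_{r_{j-1}\le|z|\le r_j}|f|/M\Big)_j\Big\|_{\ell^p}.\tag{3.2}$$
*In particular, $K\asymp M$.*

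*Proof.* The third quantity dominates $\|f\|$ because $\|e_j\|=1$, and it is $\lesssim\|y\|_{\ell^p}$ by (3.1). It remains to prove $\|y\|_{\ell^p}\lesssim\|f\|$. For $p=\infty$ this is Cauchy's inequality.

Let $p<\infty$. By (3.1), for a large fixed $L_0$ the annuli $B_n=\{r_{n-L_0}\le|z|\le r_{n+L_0}\}$ satisfy
$$\int_{B_n}|e_n|^pd\mu\ge\tfrac12,\qquad \int_{B_n}|e_m|^pd\mu\lesssim e^{-c(m-n)^2}.$$
They also have bounded overlap.

By the formulas of Viète and Jensen, the coefficients of a polynomial of degree at most $2l$ are bounded by $4^l$ times its geometric mean on the unit circle. Apply this on each circle to $\sum_{|m-n|\le l}y_me_m$ and integrate over $B_n$:
$$|y_n|\lesssim4^l\Big(\|f\|_{L^p(B_n,\mu)}+\Big\|\sum_{|m-n|>l}y_me_m\Big\|_{L^p(B_n,\mu)}\Big).$$
Therefore $\|y\|_{\ell^p}\lesssim4^l\|f\|+4^le^{-cl^2}\|y\|_{\ell^p}$, with constants independent of $l$. If $y\in\ell^p$, a large $l$ gives the claim.

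For general $f\in F$ and $s<1$, the bound $m_\infty(f,sr)\le C_sm_p(f,r)$ gives $|y_n|s^n\le C_s\|f\|$. So every dilate $f(sz)$, $s<1$, has coefficients in $\ell^p$, and its norm is at most $\|f\|$. Let $s\to1$. ∎

**Proof of Theorem B.** Multiplying the two inequalities in (B2) shows that (B2) implies thinness. By Proposition 3, we may therefore assume in both directions that $F$ is thin. If $\lambda_0=0$, we move it slightly.

Put $q_n=w_n/|\lambda_0\cdots\lambda_{n-1}|$. Condition (B2) says exactly that
$$1/q_n\quad\text{and}\quad q_n/|\lambda_n|=q_{n+1}/r_n\quad\text{decay geometrically}.\tag{3.3}$$
It also implies
$$r_{n-1}\lesssim|\lambda_n|\lesssim r_n.\tag{3.4}$$
Under (3.4), each annulus $R\le|z|\le2R$ contains boundedly many points of $\Lambda$. Hence $J(r_n)\asymp r_n^{n+1}/|\lambda_0\cdots\lambda_n|$, that is,
$$Q(r_n)\asymp q_{n+1}.\tag{3.5}$$

*Necessity.* If $r_{j-1}\le|\lambda|\le r_j$, then $K\asymp|e_j|$ on $D(\lambda,|\lambda|/2)$. So $K(\lambda)\ell_\lambda/e_j$ is uniformly bounded on this disc and has modulus $\asymp1$ at its centre. The Schwarz lemma gives (B1).

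By (2.6) and (3.2), $Q(r)\lesssim Q(s)$ and $Q(s)/s\lesssim Q(r)/r$ for $r\le s$. As a function of $\log r$, $\log Q$ has slope at most $-1$ for $r_n<r<|\lambda_n|$, and slope at least $2$ for $|\lambda_n|<r<r_{n-1}$. This forces (3.4), and hence (3.5).

If $p<\infty$, then (2.6) with $R=r_m$ and (3.2) give
$$\sum_n\Big(\frac{r_m\,q_{n+1}}{r_m+r_n}\Big)^p\lesssim q_{m+1}^p.$$
By (E), this implies (3.3).

If $p=\infty$, then (2.3) on the whole circle $|z|=r_n$ gives
$$\frac1{q_{n+1}}\lesssim\sum_\lambda\frac{|e_n(\lambda)|}{|G'(\lambda)|(r_n+|\lambda|)}.$$
We have $\sum_n|e_n|\lesssim K$ and $\frac{r_n}{(r_m+r_n)(r_n+|\lambda|)}\le\frac1{r_m+|\lambda|}$. Therefore
$$\sum_n\frac{r_n}{(r_m+r_n)q_{n+1}}\lesssim\Gamma(0,r_m)\lesssim\frac1{q_{m+1}},$$
where the last step uses (2.5) with $r=R=r_m$. Again (E) gives (3.3).

*Sufficiency.* The restriction map is bounded by (3.2) and (3.4). If $f\in F\setminus\{0\}$ vanished on $\Lambda$, Jensen's formula would give $J(r)\lesssim m_\infty(f,r)\lesssim M(r)$ for $r\ge1$. This contradicts $Q(r_n)\asymp q_{n+1}\to\infty$. So the map is injective.

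Let $G_n=\prod_{k\ne n}(1-z/\lambda_k)$. By (B1) and (3.4),
$$|G_n(\lambda_n)|\asymp\frac{|\lambda_n|^n}{|\lambda_0\cdots\lambda_{n-1}|}\asymp q_nK(\lambda_n).$$
Apply Cauchy's inequality on the circle through the $m$-th zero of $G_n$. It shows that the $m$-th Taylor coefficient of $G_n$ is at most a constant divided by the product of the moduli of its first $m$ zeros. Thus the coefficient of $e_m$ in $K(\lambda_n)G_n/G_n(\lambda_n)$ is
$$\lesssim\frac{q_m}{q_n}\quad(m\le n),\qquad\lesssim\frac{q_m/|\lambda_m|}{q_n/|\lambda_n|}\quad(m>n).$$
By (3.3), both bounds are $\lesssim\theta^{|m-n|}$. Such a matrix is bounded on every $\ell^p$. By Lemma 4, the Lagrange series solves every interpolation problem in $F$. ∎

**Proof of Theorem A(i).** Necessity is Proposition 3. Conversely, if $r_{n+L}\ge2r_n$ for all $n$, the points $\lambda_n=\sqrt{r_{n-1}r_n}\,e^{2\pi in/L}$ satisfy (B1) and (B2). ∎

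## 4. Skeletons and the geometry of $F$

From now on $1<p<\infty$.

**Lemma 5.** *A skeleton exists.*

*Proof.* The sequence $u(n)=\log w_n$ is convex, with slopes $\log r_n\to\infty$. Define the *defect* of an integer interval as the maximum on it of its chord minus $u$. We use two elementary facts.

1. An interval of length $N$, with chord slope $t$ and all slopes in $[a,b]$, has defect at most $N\min(t-a,b-t)$.
2. Join adjacent intervals of lengths $N,N'$ and chord slopes $t\le t'$. The new defect exceeds the larger old defect by at most $\min(N,N')(t'-t)$.

Let $n_{k+1}$ be the largest integer for which $[n_k,n_{k+1}]$ has defect at most $1$. The chord slope of this block is $t_k=\log R_k$. Fact 1, applied to $[n_k,n_{k+1}+1]$, gives $t_{k+1}-t_k>1/(2N_k)$.

Call $k$ *bad* if $t_{k+1}-t_k<1/(2N_{k+1})$. In that case block $k+1$ has defect less than $1/2$, by fact 1. Extending it by one step raises its defect above $1$, so fact 2 gives $t_{k+2}-t_{k+1}>1/2$. Thus $k+1$ is not bad.

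For each bad $k$, join blocks $k$ and $k+1$. At the remaining nodes the slope gaps and the adjacent lengths can only increase, so the second condition in (1.2) holds. All defects are now at most $3/2$. Hence $|e_n|\le e^{3/2}\max(|E_k|,|E_{k+1}|)$ for $n$ in the $k$-th new block, which is the first condition. ∎

Fix a skeleton. Put $R_{-1}=0$, $A_k=\{R_{k-1}\le|z|\le R_k\}$ and $H_k=\max(|E_k|,|E_{k+1}|)$. Multiplying the ratios $E_{i+1}/E_i$ and using (1.2), we get
$$M\asymp|E_j|\quad\text{and}\quad|E_k|\lesssim\theta^{|j-k|}|E_j|\qquad\text{on }A_j.\tag{4.1}$$
By log-convexity, $E_k(R_k)\le e_n(R_k)\le M(R_k)$ for $n_k\le n\le n_{k+1}$. Hence $r_n\asymp R_k$ for $n_k\le n<n_{k+1}$.

Call the skeleton *sparse* if $\sup_r\nu(r,2r)<\infty$. Note that (C2) implies sparseness.

**Lemma 6.** *For every entire $f$,*
$$\|f\|^p\asymp\sum_k\frac{m_p(f,R_k)^p}{M(R_k)^p}\asymp\sum_k\sup_{R_{k-1}\le r\le R_k}\frac{m_p(f,r)^p}{M(r)^p}.$$
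*If (1.1) holds, the skeleton is sparse.*

*Proof.* Let $f_k$ be the part of the Taylor series of $f$ with $n_k\le n<n_{k+1}$, and put $x_k=m_p(f_k,R_k)/M(R_k)$. By Riesz's theorem, $m_p(f_k,r)\lesssim m_p(f,r)$.

If $f_k\ne0$, then $\log m_p(f_k,r)$ is convex in $\log r$, with slopes in $[n_k,n_{k+1}-1]$. Hence $m_p(f_k,r)\lesssim x_kH_k(r)$. By (4.1),
$$m_p(f,r)/M(r)\lesssim\sum_k\theta^{|j-k|}x_k\qquad\text{on }A_j.$$
So both sums in the lemma are comparable to $\sum x_k^p$. They dominate $\|f\|^p$, because $\int_{A_j}M^pd\mu\lesssim1$.

Conversely, convexity gives $\xi\in[n_k,n_{k+1}-1]$ with $m_p(f_k,r)\ge m_p(f_k,R_k)(r/R_k)^\xi$ for all $r$. We have $e_\xi(R_k)\lesssim M(R_k)$. This is trivial for integer $\xi$, and otherwise follows from (1.3), since $r_{j+1}\asymp R_k$. Consequently
$$m_p(f,r)\gtrsim x_ke_\xi(r),\qquad e_\xi(r)\lesssim H_k(r).$$
By (4.1), the probability measure $e_\xi(|z|)^pd\mu$ has mass at least $1/2$ on $B_k=\bigcup_{|j-k|\le L_0}A_j$, for a fixed large $L_0$. So $x_k^p\lesssim\int_{B_k}|f|^pd\mu$. Summing over $k$ proves the norm equivalence.

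In the same way $\int_{B_k}|E_k|^pd\mu\ge1/2$, while $\sum_k|E_k|^p\lesssim M^p$. Thus the integral in (1.1) is $\gtrsim\nu(R,2R)-2L_0-1$. ∎

**Enlarged annuli.** For a small fixed $\kappa>0$ put
$$\Omega_k=\{R_{k-1}e^{-2\kappa/N_{k-1}}<|z|<R_ke^{2\kappa/N_k}\},$$
and define $\Omega_k'$ in the same way with $\kappa$ in place of $2\kappa$. For $k=0$ take the corresponding discs. By (1.2):

- $\Omega_k\subset A_{k-1}\cup A_k\cup A_{k+1}$, and $M\asymp|E_k|$ on $\Omega_k$;
- $\rho\asymp\operatorname{dist}(\cdot,\partial\Omega_k)$ on $\Omega_k'$, and $\rho\asymp\rho_k$ on $T_k$;
- for $z\in A_k$ there are a boundary circle $T_j$ of $A_k$ and a point $y\in T_j$ with
$$\rho_j+|z-y|\asymp\rho(z).\tag{4.2}$$

The function $\rho$ is $1$-Lipschitz. Fix $c_0\le1/2$ so small that $D_z=D(z,c_0\rho(z))\subset\Omega_k'$ for $z\in A_k$. For $f$ analytic in $\Omega_k$ and $z\in A_k$, define
$$\|f\|_k=\sup_{r\in\Omega_k,\ r>0}\frac{m_p(f,r)}{M(r)},\qquad f^*(z)=\sup_{D(z,c_0\rho(z)/2)}\frac{|f|}M,\qquad\omega(z)=\frac{\rho(z)}{1+|z|}.$$
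Lemma 6 gives $\sum_k\|f\|_k^p\asymp\|f\|^p$ for entire $f$.

Subharmonicity of $|f/E_k|^p$ gives $f^*(z)^p\lesssim\rho(z)^{-2}\int_{D_z}|f/M|^pdA$. Hence
$$f^*(z)\lesssim\omega(z)^{-1/p}\|f\|_k,\qquad m_p(f^*,|z|)\lesssim\|f\|_k\qquad(z\in A_k).\tag{4.3}$$
If $f$ vanishes on $\Lambda\cap D_z$, the Schwarz lemma gives
$$|f(z)|\lesssim M(z)\,d(z)\,f^*(z).\tag{4.4}$$

**Test functions.** For $y\in T_k$ and $1\le m\le N_k$ put
$$f^-_{y,m}(z)=E_k(z)P_m(z/y),\qquad f^+_{y,m}(z)=E_{k+1}(z)P_m(y/z).$$
These are polynomials with exponents in $[n_k,n_{k+1}]$, so $m_p(f^\pm_{y,m},r)\le H_k(r)m_p(P_m,1)$. By (2.8),
$$\|f^\pm_{y,m}\|\lesssim m^{-1/p},\qquad|f^-_{y,m}|+|f^+_{y,m}|\ge H_k/2\quad\text{on }\overline D(y,R_k/m).\tag{4.5}$$
It follows that
$$K\asymp M\omega^{-1/p}.\tag{4.6}$$
Indeed, the upper bound is (4.3). Since $K\ge M$, the lower bound needs proof only when $\omega(z)$ is small. In that case take $y\in T_j$ as in (4.2), and apply (4.5) with $m=\lfloor R_j/(\rho_j+|z-y|)\rfloor\asymp1/\omega(z)$.

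## 5. Necessity in Theorem C

Let $\Lambda$ be a CIS, and let $G$ be as in Section 2.

**Condition (C2).** By (2.6) and Lemma 6, for all $R>0$,
$$\sum_k\sup_{R_{k-1}\le r\le R_k}\Big(\frac{R\,Q(r)}{R+r}\Big)^p\lesssim Q(R)^p.$$
So $Q(r)\lesssim Q(s)$ and $Q(s)/s\lesssim Q(r)/r$ for $r\le s$. By (E), the sequences $1/Q(R_k)$ and $Q(R_k)/R_k$ decay geometrically. Together these statements give (C2). In particular, the skeleton is sparse.

**Condition (C1).** For $f=K(\lambda)\ell_\lambda$, (4.3) and (4.6) give $f^*(\lambda)\lesssim|f(\lambda)|/M(\lambda)$. Separation follows from the Schwarz lemma.

Let $\sigma_k$ be the measure with mass $(H_k(\lambda)/K(\lambda))^p$ at each $\lambda\in\Lambda$. On $A_k\cup A_{k+1}$ these masses are $\asymp\omega(\lambda)$. Testing the restriction map on $E_k$, $E_{k+1}$ and $f^\pm_{y,m}$ gives
$$\sigma_k(\mathbb C)\lesssim1,\qquad\sigma_k(D(y,t))\lesssim t/R_k\quad(y\in T_k,\ t\ge\rho_k).\tag{5.1}$$

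Put $t=\delta+\rho(x)$. The first bound and sparseness, applied on dyadic annuli, give $\sum_{|\lambda|\le R}\rho(\lambda)\lesssim1+R$. This proves (C1) when $t\ge c(1+|x|)$.

If $t<c(1+|x|)$ with $c$ small, then $D(x,\delta)$ meets boundedly many $A_k$. For each of them, (4.2) provides a point $y$ on a boundary circle $T_j$ with $\rho_j+|x-y|\lesssim t$. Then $R_j\asymp1+|x|$, and the contribution of $A_k$ to the sum in (C1) is $\lesssim R_j\sigma_j(D(y,Ct))\lesssim t$.

**Condition (C3).** Let $D=D(x,\delta)$ meet $T_j$ and $T_k$. Suppose first that $\delta\gtrsim\rho_j+\rho_k$. By (1.2), this is automatic if $j\ne k$.

By (2.1) and (4.4),
$$\Gamma(x,\delta)W(z)\lesssim g_1^*(z)+g_2^*(z)\qquad(z\in D\cap T_j).\tag{5.2}$$
With (4.3), this yields
$$\Gamma(x,\delta)\|W\|_{L^p(D\cap T_j)}\lesssim R_j^{1/p}.\tag{5.3}$$

For $y\in T_k$, apply (2.2) to $f=f^-_{y,N_k}$ at the point $y$. Since $d(y)/|y-\lambda|\lesssim1/(\rho_k+|y-\lambda|)$, we obtain, using (2.8),
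$$\frac1{W(y)}\lesssim\sum_\lambda\frac{|f(\lambda)|}{|G'(\lambda)|(\rho_k+|\lambda-y|)}\lesssim\sum_\lambda\tau_\lambda\frac{H_k(\lambda)}{K(\lambda)}\frac{\rho_k}{(\rho_k+|\lambda-y|)^2}.\tag{5.4}$$
Let $\phi\ge0$ be supported on $D\cap T_k$ with $\|\phi\|_{L^p}=1$, and put
$$\Phi(\lambda)=\int\frac{\rho_k\,\phi(y)\,|dy|}{(\rho_k+|\lambda-y|)^2}.$$
By (5.4) and Hölder's inequality,
$$\int\frac\phi W\,|dy|\lesssim\Gamma(x,\delta)\,\big\|(\delta+|\lambda-x|)\Phi(\lambda)\big\|_{L^p(\sigma_k)}.$$

The kernel defining $\Phi$ has integral $\lesssim1$ over $T_k$. By (5.1), its integral against $\sigma_k$ is $\lesssim1/R_k$. Schur's test gives $\|\Phi\|_{L^p(\sigma_k)}\lesssim R_k^{-1/p}$. So the region $|\lambda-x|\le2\delta$ contributes $\lesssim\delta R_k^{-1/p}$ to the last norm.

For $|\lambda-x|>2\delta$ we have $(\delta+|\lambda-x|)\Phi(\lambda)\lesssim\rho_k\delta^{1/p'}/|\lambda-x|$. By (5.1),
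$$\int_{|\lambda-x|>2\delta}|\lambda-x|^{-p}d\sigma_k\lesssim\delta^{1-p}/R_k.$$
So this region contributes $\lesssim\rho_kR_k^{-1/p}\lesssim\delta R_k^{-1/p}$. By duality,
$$\|1/W\|_{L^{p'}(D\cap T_k)}\lesssim\delta\,\Gamma(x,\delta)R_k^{-1/p}.$$
Together with (5.3), this gives (C3).

It remains to treat $j=k$ and $\delta<\rho_k$. Let $y,z\in D\cap T_k$. The first inequality in (5.4) gives $1/W(y)\lesssim\Gamma(y,2\rho_k)N_k^{-1/p}$. Inequality (5.2) for $D(y,2\rho_k)$, together with (4.3), gives $\Gamma(y,2\rho_k)W(z)\lesssim N_k^{1/p}$. Hence $W(z)\lesssim W(y)$, and (C3) follows. ∎

## 6. Sufficiency in Theorem C

Assume (C1)–(C3), with $G(0)=1$. We interpolate in each annulus and then glue the solutions by Cauchy integrals.

**Lemma 7.** *Let $Z=\Lambda\cap\Omega_k'$. The following hold uniformly in $k$.*

(a) *$\sum_Z|f(\lambda)/K(\lambda)|^p\lesssim\|f\|_k^p$ for $f$ analytic in $\Omega_k$.*

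(b) *Any data $(c_\lambda)_{\lambda\in Z}$ are interpolated by some $h$ analytic in $\Omega_k$ with $\|h\|_k^p\lesssim\sum_Z|c_\lambda/K(\lambda)|^p$.*

*Proof.* The case $k=0$ concerns one fixed finite set and is trivial. Let $k\ge1$ and write $\Omega_k=\{a<|z|<b\}$. Divide by $E_k$ and use (4.6). The statements then concern the unweighted Hardy space of $\Omega_k$ and the measure $\sigma$ on $Z$ with masses
$$\omega(\lambda)\asymp\min(1-|\lambda|/b,\ 1-a/|\lambda|).$$

For a large constant $C_1$, the set $Z^0=\{\lambda\in Z:C_1R_{k-1}\le|\lambda|\le R_k/C_1\}$ has at most one point. To see this, note that on $[R_{k-1},R_k]$ the function $\log(J/E_k)=\log Q+O(1)$ is convex in $\log r$ with integer slopes. Two points would force slope at most $-1$ on $(R_{k-1},C_1R_{k-1})$, or slope at least $2$ on $(R_k/C_1,R_k)$. Either possibility contradicts (C2).

Split $Z\setminus Z^0$ into $Z^+$, where $|\lambda|\ge\sqrt{ab}$, and the remainder $Z^-$. On $Z^+$ we have $|\lambda|\asymp b$ and $\omega\asymp1-|\lambda|/b$. On $Z^-$ we have $|\lambda|\asymp a$ and $\omega\asymp1-a/|\lambda|$. On $Z^0$ we have $\omega\asymp1$.

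Identify $\Delta^+=\{|z|<b\}$ and $\Delta^-=\{|z|>a\}\cup\{\infty\}$ with the unit disc by $z/b$ and $a/z$. Condition (C1) has three consequences:

- $\sigma$ has bounded total mass.
- $\sigma$ is a Carleson measure in both discs. For a small Carleson box, apply (C1) with centre at a point of $Z$ in the box, and use $\rho\lesssim\operatorname{dist}(\cdot,\partial\Delta^\pm)$ on $Z$.
- Each point of $Z^\pm$ is pseudohyperbolically separated in $\Delta^\pm$ from all other points of $Z$.

Part (a) follows by splitting the Laurent series with Riesz's theorem and applying Carleson's embedding theorem in each disc.

For (b), subtract a constant so that the data vanish on $Z^0$. This increases their norm by at most a constant factor. For every $\lambda\in Z$, the set $Z^\pm\cup\{\lambda\}$ satisfies the Carleson and separation hypotheses in $\Delta^\pm$. So the Blaschke product $B^\pm$ of $Z^\pm$ in $\Delta^\pm$ satisfies $|B^\pm|\gtrsim1$ on $Z^\mp$.

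The Shapiro–Shields theorem gives $h^\pm\in H^p(\Delta^\pm)$, with the required norm bound, equal to $c_\lambda/B^\mp(\lambda)$ on $Z^\pm$ and to $0$ on $Z^0$. Take $h=B^-h^++B^+h^-$. ∎

Summing (a) over $k$ shows that the restriction map is bounded.

**Means of $W$.** The points of $\Lambda$ in $\bigcup_{y\in T_k}D_y$ are $c\rho_k$-separated, so the mean of $|\log d|$ on $T_k$ is bounded. By Jensen's formula, the geometric mean of $W$ on $T_k$ is $\asymp Q(R_k)$. It lies between $1/m_{p'}(1/W,R_k)$ and $m_p(W,R_k)$, and these are comparable by (C3). Thus
$$m_p(W,R_k)\asymp Q(R_k),\qquad m_{p'}(1/W,R_k)\asymp1/Q(R_k).\tag{6.1}$$

**Injectivity.** Let $f\in F$ vanish on $\Lambda$. Then $f/G$ is entire, and $W|f/G|\lesssim f^*$ by (4.4). By (4.3), (6.1) and (C2),
$$m_1(f/G,R_k)\lesssim\|f\|/Q(R_k)\to0.$$
Hence $f=0$.

**Surjectivity.** Since $F$ is complete, it suffices to interpolate finitely supported data with $\sum|c_\lambda/K(\lambda)|^p\le1$ by functions of bounded norm. Lemma 7 gives local solutions $h_k$, only finitely many of them nonzero, with $\sum\|h_k\|_k^p\lesssim1$.

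The function $\phi_k=(h_k-h_{k+1})/G$ is analytic in $\Omega_k'\cap\Omega_{k+1}'$. Put $\eta_k=m_p(W\phi_k,R_k)$. By (4.3) and (4.4), $\sum\eta_k^p\lesssim1$. Define
$$u_k(z)=\frac1{2\pi i}\int_{T_k}\frac{\phi_k(\zeta)}{\zeta-z}\,d\zeta,\qquad f=h_j-G\sum_ku_k\quad\text{in the interior of }A_j.$$
The inner and outer boundary values of $u_k$ on $T_k$ differ by $\phi_k$. So the jumps of $f$ cancel, $f$ extends to an entire function, and $f(\lambda)=c_\lambda$ on $\Lambda$.

We claim that
$$m_p(Wu_k,R_j)\lesssim\theta^{|j-k|}\eta_k,\tag{6.2}$$
where either boundary value may be used when $j=k$.

*Case $R_j/R_k\notin[\frac12,2]$.* By Hölder's inequality and (6.1), $|u_k|\lesssim\frac{R_k}{R_j+R_k}\,\eta_k/Q(R_k)$ on $T_j$. So the left side of (6.2) is
$$\lesssim\frac{R_k}{R_j+R_k}\,\frac{Q(R_j)}{Q(R_k)}\,\eta_k,$$
and (C2) gives the claim.

*Case $j=k$.* By (C3), $W^p$ is an $A_p$ weight on $T_k$, uniformly in $k$. The claim is the weighted bound for the Riesz projection.

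*Case $j\ne k$ and $R_j/R_k\in[\frac12,2]$.* Here $|j-k|$ is bounded, by sparseness. Partition both circles by the same rays into arcs of length $\asymp|R_j-R_k|$. Let $I\subset T_j$ and $I'\subset T_k$ be corresponding arcs. By (C3) and Hölder's inequality, $\int_IW^p\lesssim\int_{I'}W^p$.

On the side of $T_k$ containing $T_j$, the function $u_k$ is the Poisson integral of its boundary values. Hence $\sup_I|u_k|$ is at most a constant times the infimum over $I'$ of the maximal function of those values. Sum over the arcs, and apply the weighted maximal theorem and the case $j=k$. This proves (6.2).

Since $|G|\le MW$, we conclude that
$$\frac{m_p(f,R_j)}{M(R_j)}\lesssim\|h_j\|_j+\sum_k\theta^{|j-k|}\eta_k.$$
Lemma 6 gives $\|f\|\lesssim1$. Theorem C is proved. ∎

**Remark.** The function $G$ is determined explicitly by $\Lambda$:
$$G=\lim_{k\to\infty}\Pi_k,\qquad\Pi_k(z)=\prod_{|\lambda|<R_k}\frac{1-z/\lambda}{1-\bar\lambda z/R_k^2}.$$
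Indeed, $|\Pi_k|=J(R_k)$ on $T_k$. The function $\log|G/\Pi_k|$ is harmonic in $|z|<R_k$ and vanishes at $0$. By (6.1) its $L^1$ mean on $T_k$ is bounded, so it tends to $0$ locally uniformly.

## 7. Proof of Theorem A(ii)

Necessity was proved in Section 2. Assume (1.1), so that the skeleton is sparse by Lemma 6.

Choose $L$ with $R_{k+L}\ge16R_k$ for all $k$. By sparseness, there are numbers $s_i\in[R_{iL}/4,R_{iL}/2]$ with $|\log(s_i/R_k)|\ge c$ for all $i,k\ge0$. Put $N_k'=N_k-1$ if $L$ divides $k$, and $N_k'=N_k$ otherwise. Let $\Lambda$ be the zero set of
$$G(z)=\prod_i\Big(1-\frac z{s_i}\Big)\prod_{k:\,N_k'>0}\Big(1-\Big(\frac z{R_k}\Big)^{N_k'}\Big).$$
We verify the conditions of Theorem C.

*(C1).* The points on $T_k$ are equally spaced, with arc length gaps $\asymp\rho_k$. All other points are at distance $\gtrsim\rho_k$ from $T_k$. Also $\rho(s_i)\asymp s_i$, and $s_i$ is at distance $\gtrsim s_i$ from the other points. This gives separation.

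A circle of radius $R$ carrying points of $\Lambda$ contributes $\lesssim\min(R,\delta+\rho(x))$ to the sum in (C1). If $\delta\le|x|/2$, boundedly many of these circles meet $D(x,\delta)$. Otherwise, the radii of those that meet it have sum $\lesssim\delta$.

*(C2).* Since $M(r)\asymp\prod_k\max(1,r/R_k)^{N_k}$, we have
$$Q(r)\asymp\prod_i\frac{\max(1,r/s_i)}{\max(1,r/R_{iL})}.$$
The right side is proportional to $r$ on each interval $[s_i,R_{iL}]$, and constant on each interval $[R_{iL},s_{i+1}]$. The endpoints of every such interval have ratio at least $2$. This gives (C2).

*(C3).* If $j\ne k$ and $N_j'>0$, then (1.2) and sparseness give $N_j'|\log(R_j/R_k)|\gtrsim|j-k|$. So on $T_k$, the product of all factors of $G$ other than the one belonging to $T_k$ has modulus $\asymp J(R_k)$. The remaining factor has modulus $\asymp d$, and $d\asymp1$ on $T_k$ if that factor is absent.

Hence $W\asymp Q(R_k)$ on $T_k$. Since $Q(R_j)\asymp Q(R_k)$ for comparable radii, (C3) follows.

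By Theorem C, $\Lambda$ is a CIS. ∎
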